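# The genealogy of directed polymers on a torus, up to and including the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a population of $N=L^d$ individuals on a torus of dimension $d\ge3$, whose fitnesses are the partition functions of a directed polymer in random medium. On the complete graph, the same dynamics is the extended Wright–Fisher model studied by Cortines. We determine the limiting genealogy in the whole weak disorder phase. It is Kingman's coalescent up to and including the $L^2$ threshold. Beyond this threshold it is the $\mathrm{Beta}(2-p,p)$-coalescent, where $p$ is the tail exponent of the limiting partition function. Multiple collisions thus appear even when the disorder is bounded. At the critical temperature the limit is the $\mathrm{Beta}(1-2/d,1+2/d)$-coalescent, whatever the law of the disorder. We also find the order of the coalescence times, up to a factor $N^{o(1)}$ when $p=1+2/d$.

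## 1. Introduction

Selection changes the shape of genealogical trees. Brunet, Derrida, Mueller and Munier [3] predicted that rapidly adapting populations are described by the Bolthausen–Sznitman coalescent, whereas neutral ones are described by Kingman's coalescent. Brunet, Derrida and Simon [4] observed that the ancestral lines of a population under selection behave as directed polymers in random medium. They proposed that the resulting trees fall into universality classes which depend on the dimension of the habitat.

Most rigorous results concern populations without geographical structure. Berestycki, Berestycki and Schweinsberg [2] obtain the Bolthausen–Sznitman coalescent for branching Brownian motion with absorption. Cortines [7] obtains it for a solvable polymer on the complete graph. He also considers a Wright–Fisher model with i.i.d. fitnesses. As in Schweinsberg's model [17], a finite variance leads to Kingman's coalescent and a tail of index $\alpha\in(1,2)$ leads to a Beta-coalescent.

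Less is known in finite dimension. Neutral populations on a torus go back to Cox [8]. With selection, the trees were measured numerically in dimensions one and two in [4], and Ganguly, Schweinsberg and Shuai [9] study the one-dimensional tree in the directed landscape. We know of no earlier limit theorem for the genealogy of polymers in dimension $d\ge3$, where the polymer has a phase transition. We prove one here, on the whole high temperature side of the transition and at the transition itself.

Let $d\ge3$, let $L$ be odd, and put one individual at each of the $N=L^d$ sites of $\mathbb T=(\mathbb Z/L\mathbb Z)^d$. Let $P$ be the transition matrix of the simple random walk. Let $\omega$ be a non-constant random variable with all exponential moments. For $\beta>0$, let $Y_t(x)$ be i.i.d. copies of $Y=e^{\beta\omega}/\mathbb E e^{\beta\omega}$. Starting from any positive $Z_0$, the fitnesses evolve by
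$$Z_t(x)=Y_t(x)\sum_yP(x,y)Z_{t-1}(y).\tag{1.1}$$
Given all the fitnesses, the individuals choose their parents independently. The individual $(t,x)$ chooses $(t-1,y)$ with probability proportional to $P(x,y)Z_{t-1}(y)$. If $P(x,y)$ is replaced by $1/N$, this is the model of [7, Theorem 1.2], with independent generations. On the torus, fitness is inherited.

Run (1.1) on $\mathbb Z^d$ from a unit mass at the origin. The total mass $W_t$ is a martingale, with limit $W$. One says that *weak disorder* holds if $W>0$ a.s. There is $\beta_c\in(0,\infty]$ such that weak disorder holds for $\beta<\beta_c$ and fails for $\beta>\beta_c$ [6]. Put
$$p=\sup\{q\ge1:\ \sup_t\mathbb EW_t^q<\infty\},\qquad \alpha=\min(p,2).$$
Junk and Lacoin [11, 12] proved that $p\ge1+2/d$ in weak disorder. They also proved that, if $\beta_c<\infty$, weak disorder holds at $\beta_c$ and $p(\beta_c)=1+2/d$. The cases $p>2$, $p=2$ and $p<2$ correspond to $\beta<\beta_2$, $\beta=\beta_2$ and $\beta>\beta_2$, where $\beta_2$ is the threshold for boundedness in $L^2$. When finite, $\beta_2$ is strictly smaller than $\beta_c$; see the references in [11].

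Sample $n$ individuals uniformly without replacement from generation $T_N$. Let $\Pi^{N,n}_t$ be the partition of $[n]=\{1,\dots,n\}$ according to their ancestors in generation $T_N-t$.

**Theorem 1.1.** *Assume weak disorder. There is a sequence $c_N>0$ with $L^2c_N\to0$ such that, for any initial fitnesses and any $T_N$ with $c_NT_N\to\infty$, the finite-dimensional distributions of $(\Pi^{N,n}_{\lfloor t/c_N\rfloor};t\ge0)$ converge. The limit is the restriction to $[n]$ of:*

*(a) Kingman's coalescent, if $p\ge2$;*

*(b) the $\mathrm{Beta}(2-p,p)$-coalescent, if $p<2$.*

*In particular, at $\beta=\beta_c<\infty$ the limit is the $\mathrm{Beta}(1-2/d,1+2/d)$-coalescent, for every law of $\omega$.*

**Theorem 1.2.** *The time scale satisfies*
$$\frac1{c_N}\asymp\begin{cases}N&\text{if }p>2,\\ N/\log N&\text{if }p=2,\\ N^{p-1}&\text{if }1+2/d<p<2.\end{cases}$$
*If $p=1+2/d$, then $1/c_N=L^{2+o(1)}$ and $1/c_N\gg L^2$.*

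The limits are those found in [7, 17], but the mechanism is different. In those papers the heavy tail is an assumption. Here $Y$ may be bounded, and nobody has more than $2d$ children. Large families come from rare episodes in which fitness accumulates locally over many generations.

The statistic used in [4] to distinguish universality classes is the ratio of the mean coalescence times of three and of two individuals. For our limiting coalescent it equals $(2+3\alpha)/(2+2\alpha)$. At the critical point this is
$$\frac{5d+6}{4d+4}.$$
As $d\to\infty$, the critical coalescent tends to the Bolthausen–Sznitman coalescent, and the ratio tends to the mean-field value $5/4$.

We use finite-dimensional distributions because a multiple collision may consist of several mergers in nearby generations. We do not treat strong disorder, which includes zero temperature.

The paper is organized as follows. Section 2 collects definitions and known results. In Section 3 we compare the population with one whose generations are independent, and we deduce Theorem 1.1 from Proposition 3.3. That proposition and Theorem 1.2 are proved in Section 4. Two appendices contain the estimates on the torus and a regular variation result.

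## 2. Coalescent processes and directed polymers

### 2.1. Beta-coalescents

For $1<\alpha<2$, the $\mathrm{Beta}(2-\alpha,\alpha)$-coalescent is the Markov chain on partitions in which any given $k$ of $b$ blocks merge at rate
$$\lambda_{b,k}=\frac{B(k-\alpha,b-k+\alpha)}{B(2-\alpha,\alpha)},\qquad 2\le k\le b.$$
No other transitions occur [16, 17]. For $\alpha=2$ we set $\lambda_{b,k}=\mathbf 1\{k=2\}$, which gives Kingman's coalescent. The choice $\alpha=1$ gives the Bolthausen–Sznitman coalescent.

### 2.2. Weak disorder

We assume weak disorder from now on. The proofs use the following result.

**Theorem 2.1 (Junk and Lacoin [11]).** *We have $1+2/d\le p<\infty$ and $\mathbb P(W>u)\asymp u^{-p}$ for $u\ge1$. For every $r>p$, $\mathbb EW_t^r$ grows exponentially in $t$.*

We write $|f|_r$ for the $l^r$ norm of a function on $\mathbb T$ or $\mathbb Z^d$, and $\|X\|_q$ for the norm in $L^q(\mathbb P)$. Constants $c,C>0$ do not depend on $L$. Let $\chi=\operatorname{Var}Y$, and let $\mathcal F_t$ be generated by the weights up to time $t$. For summable $f\ge0$ put
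$$A_{s,t}f=Y_tP\cdots Y_{s+1}Pf,\qquad f_t=A_{0,t}f,\qquad M_t(f)=|f_t|_1 .$$
On $\mathbb Z^d$ put $W(f)=\lim_tM_t(f)$. We use the following elementary facts.

- $M_t(f)$ is a martingale with bracket $\chi\sum_{s<t}|Pf_s|_2^2$, and $|f|_2^2/(2d)\le|Pf|_2^2\le|f|_2^2$.
- If $|f|_1=1$, then $M_t(f)$ is a convex combination of copies of $M_t(\delta_0)$.
- By time reversal, the adjoint $A_{0,t}^*\delta_x$ has the law of $Y\cdot PA_{0,t-1}\delta_x$, with $Y$ independent.
- For martingale differences and $1\le q\le2$, $\mathbb E|\sum D_i|^q\le C\sum\mathbb E|D_i|^q$ (von Bahr–Esseen [18]).

On the torus, $P^t$ satisfies Gaussian upper bounds for $t=O(L^2)$. Since $L$ is odd, we also have
$$c\le NP^t(x,y)\le C,\qquad |NP^t(x,y)-1|\le Ce^{-ct/L^2}\qquad(t\ge L^2).\tag{2.1}$$

**Lemma 2.2.** *For $f\ge0$, $s\le t$ and $K>0$,*
$$\mathbb E\sum_{s\le u<t}|f_u|_2^2\,\mathbf 1\{M_u(f)\le K\}\le CK\,\mathbb E|M_t(f)-M_s(f)|.$$

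*Proof.* By scaling we may take $K=1$. We have $\mathbb Ee^{-a(Y-1)}\ge1+c\,a^2\mathbf 1\{a\le1\}$ for $a\ge0$. Taking the product over sites,
$$\mathbb E[e^{-M_{u+1}(f)}\mid\mathcal F_u]-e^{-M_u(f)}\ge c|Pf_u|_2^2\,\mathbf 1\{M_u(f)\le1\}.$$
Take expectations and sum over $u$. ∎

### 2.3. Ancestral lines

Give a path $S=(S_0,\dots,S_T)$ the *weight*
$$\nu(S)=Z_0(S_0)\prod_{t=1}^TP(S_{t-1},S_t)Y_t(S_t).$$
The parent probabilities telescope. Thus, given the weights, the ancestral line of $(T,x)$ has law $\nu(\cdot\mid S_T=x)$.

To construct several ancestral lines, draw conditionally independent paths, called *replicas*, and follow them backward in time. Whenever some of the remaining replicas *meet*, that is, occupy the same site at the same time, merge their blocks and keep the replica with the smallest label. If some replicas meet pairwise and meet no other replica, they end in a single block.

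The weight of a pair of paths is the product of their weights. Two paths that avoid each other use distinct variables $Y_t(x)$. Hence, for pairs started from profiles $f$ and $f'$,
$$\mathbb E[\text{weight of pairs whose last meeting is at time }t\mid\mathcal F_t]\le\langle f_t,f'_t\rangle,\tag{2.2}$$
$$\mathbb E[\text{weight of pairs that never meet}]\le|f|_1|f'|_1.\tag{2.3}$$
By stopping the partial sums in (2.2), we see that the weight of the pairs that meet tends to zero in probability whenever $\sum_t\langle f_t,f'_t\rangle$ does.

## 3. Relation with a population with independent generations

We first show that the population forgets its profile in a time slightly longer than $L^2$, and that lines rarely meet in so short a time. Put $m=\lfloor L^{1/4}\rfloor$. Let $Uf$ be the constant function $N^{-1}\sum_xf(x)$.

**Lemma 3.1.** *(a) Let $1<q<\alpha$ and $K\ge1$. For $1\le t\le KL^2$ and $x\in\mathbb T$,*
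$$\|M_t(\delta_0)\|_q\le C,\qquad\|A_{0,t}\delta_0(x)\|_q\le Ct^{-d/2},\qquad a_t:=\mathbb E|A_{0,t}\delta_0|_q^q\le Ct^{-d(q-1)/2}.$$

*(b) There are integers $h=h_N$ with $h/L^2\to\infty$, and numbers $\varepsilon_N\to0$ with $\varepsilon_N\ge N^{-1/2}$, such that*
$$\mathbb E|A_{0,2h}\delta_0-A_{h,2h}UA_{0,h}\delta_0|_1\le\varepsilon_N.\tag{3.1}$$
*Moreover, for $f\ge0$ with $|f|_1=1$ and $t\ge m$,*
$$\mathbb E|f_t|_2+\mathbb E|M_{t+3h}(f)-M_t(f)|\le\varepsilon_N.\tag{3.2}$$
*If $f$ is constant, (3.2) holds for all $t\ge0$.*

*Proof.* See Appendix A. ∎

**Lemma 3.2.** *Let $|Z_0|_1=1$ and let $I=[s,u]\subset[0,T]$ have length at most $2h$. Suppose that $s\ge m$ or that $Z_0$ is constant. Then*
$$\mathbb E\big[1\wedge\nu^{\otimes2}(\text{the two paths meet during }I)\big]\le C\varepsilon_N^c.$$

*Proof.* Let $V(y)=|A_{u,T}\delta_y|_1$. Put $\bar V=N^{-1}|A_{u+L^2,T}1|_1$ if $u+L^2\le T$, and $\bar V=1$ otherwise. By Lemma 3.1(a) and Minkowski's inequality, $\mathbb E[V(y)^q\mid\bar V]\le C\bar V^q$.

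With probability at least $1-2/K$ we have $\bar V\le K$ and $\sup_tM_t(Z_0)\le K$. Restrict to this event. The pairs in which some path has $V(S_u)>K'$ have mean weight at most $CK^{1+q}K'^{\,1-q}$. The other pairs that meet during $I$ have mean weight at most $CK'^{\,2}K\varepsilon_N$. This follows from (2.2) applied up to time $u$, Lemma 2.2 and (3.2). Take $K'=\varepsilon_N^{-1/4}$, and take for $K$ a small power of $1/\varepsilon_N$. ∎

We now define the stretch of time that will act as one generation. Start from the flat profile, and write
$$z_t=A_{0,t}(1/N),\qquad M_t=|z_t|_1.$$
Let $\sigma_0$ be the exit time of $M_t$ from $[1/2,2]$, and set
$$\Theta(t)=\mathbb E\sum_{s<t\wedge\sigma_0}|z_s|_2^2.$$
By Lemma 2.2 and (3.2),
$$\Theta(t+3h)-\Theta(t)\le C\varepsilon_N\qquad(t\ge0).\tag{3.3}$$
On the other hand $\Theta(N)\ge c$. Indeed $|z_s|_2^2\ge1/(4N)$ for $s<\sigma_0$, while $\mathbb P(\sigma_0<N)\le4\chi\Theta(N)$.

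Let $\ell$ be the least integer with $\Theta(\ell)\ge1/\log(1/\varepsilon_N)$. Write $\Theta=\Theta(\ell)$ and $\sigma=\sigma_0\wedge\ell$. Then
$$\Theta\to0,\qquad\ell/h\to\infty,\qquad\varepsilon_N^c=o(\Theta)\ \text{ for every }c>0.\tag{3.4}$$
We have $\mathbb E(M_\sigma-1)^2\le\chi\Theta$, and $M_\sigma\in[1/2,2]$ implies $\sigma=\ell$. Therefore
$$\mathbb E\big[1+M_\sigma^2;\,M_\sigma\notin[\tfrac12,2]\big]\le C\Theta,\qquad\mathbb E\big[(M_\ell-1)^2\wedge|M_\ell-1|\big]\le C\Theta.\tag{3.5}$$

We call a time interval of length $\ell$ a *window*. Let $\mu$ be the normalized path weight on $[0,\ell]$ with flat initial profile. Let $\pi_N$ be the probability that two replicas drawn from $\mu$ meet. All such probabilities are averaged over the weights. We define
$$c_N=\pi_N/\ell.$$

**Proposition 3.3.** *(a) $\pi_N\asymp\Theta$.*

*(b) $\mathbb P(M_\ell<1/2)=o(\Theta)$.*

*(c) Draw $b$ replicas from $\mu$ and merge them as in Section 2.3. The probability that a given set of $k\ge2$ replicas merges, and nothing else happens, is $(\lambda_{b,k}+o(1))\pi_N$. Every other non-trivial outcome has probability $o(\pi_N)$.*

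*Proof of Theorem 1.1, assuming Proposition 3.3.* By (3.4), $L^2c_N\le hc_N\to0$. Fix $t_0>0$ and let $J=\lceil t_0/\pi_N\rceil$, so that $J\le C/\Theta$. By conditioning on an earlier generation, we may assume that $T_N=T=J\ell+3h$ and $|Z_0|_1=1$. All the estimates below are uniform in $Z_0$. Sampling with replacement changes probabilities by $O(1/N)$, so we do that.

Put $s_j=2h+j\ell$ for $0\le j\le J$, and call $[s_j-h,s_j+h]$ a *junction*. Define a modified weight $\tilde\nu$ by moving the path to a uniform site at each time $s_j$. Once $\tilde\nu$ is normalized, the pieces in the windows $[s_{j-1},s_j]$ are independent of each other and of $S_T$. Their laws are i.i.d. copies of $\mu$.

Record only the positions at times outside the interiors of the junctions. Passing from $\nu$ to $\tilde\nu$ replaces $A_{s_j-h,s_j+h}$ by $A_{s_j,s_j+h}UA_{s_j-h,s_j}$. Make these replacements one at a time. The other factors are independent of the one being replaced, and their means are Markov kernels. By (3.1), the mean total variation distance between the recorded measures is at most $(J+1)\varepsilon_N=o(1)$. For a uniform site $x$, the same bound holds for
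$$\nu_x=N\nu(\cdot\,;S_T=x)\quad\text{and}\quad\tilde\nu_x=N\tilde\nu(\cdot\,;S_T=x).$$

The total mass of $\tilde\nu_x$ is
$$M_{2h}(Z_0)\cdot\prod_{j=1}^JM^{(j)}\cdot A_{T-h,T}1(x),$$
where the $M^{(j)}$ are independent copies of $M_\ell$. We check that each of the three factors is bounded away from zero in probability.

By (3.2), $M_{2h}(\delta_0)$ and $M_{h-1}(\delta_0)$ converge in law to $W>0$. Time reversal then takes care of the last factor. For the first, Markov's inequality gives
$$\mathbb P(M_{2h}(Z_0)<\eta/2)\le2\,\mathbb P(M_{2h}(\delta_0)<\eta).$$
For the product, all the $M^{(j)}$ are at least $1/2$ with probability tending to one, by Proposition 3.3(b). Moreover, the identity $1/y=2-y+(y-1)^2/y$ and (3.5) give $\mathbb E[M_\ell^{-1};M_\ell\ge1/2]\le1+C\Theta$. Since $(1+C\Theta)^J$ is bounded, Markov's inequality applies.

It follows that the replicas of the two models can be coupled to agree at all recorded times, with probability tending to one.

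The average of $\nu_x\otimes\nu_{x'}$ over $x,x'$ is $\nu^{\otimes2}$. Since $J\varepsilon_N^c\to0$, Lemma 3.2 and Jensen's inequality show that, with probability tending to one, the true replicas meet in no junction. In one modified window, the probability of a meeting during the first or last $h$ steps is $o(\Theta)$, by Lemma 3.2 and Proposition 3.3(b). So these meetings can be ignored as well.

Consequently $(\Pi^{N,n}_{h+j\ell})_{0\le j\le J}$ agrees, with probability tending to one, with a Markov chain started from singletons. By Proposition 3.3(c), its transition matrix is $\mathrm{Id}+\pi_N(\mathcal Q+o(1))$, where $\mathcal Q$ is the generator with rates $\lambda_{b,k}$. After speeding up time by $1/\pi_N$, this chain converges to the coalescent. Intermediate times are handled by monotonicity of the partitions, because the limit has no fixed discontinuity. ∎

## 4. Proof of Proposition 3.3 and Theorem 1.2

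We begin by extending the estimates of Lemma 3.1 to a whole window.

**Lemma 4.1.** *The following hold uniformly over $f\ge0$ with $|f|_1\le2$.*

*(a) $\max_{m\le t\le\ell}\mathbb E|M_t(f)-M_m(f)|\to0$. In particular, the variables $M_\ell(\delta_0)$ are uniformly integrable.*

*(b) $\displaystyle\lim_{\theta\to0}\limsup_{N}\sup_{|f|_\infty\le\theta}\max_{t\le\ell}\mathbb E\big|M_t(f)-|f|_1\big|=0$.*

*Proof.* For (a) it suffices to take $f=\delta_0$ and $t=\ell$. By (3.1), $M_\ell(\delta_0)$ is within $\varepsilon_N$ in $L^1$ of $M_h(\delta_0)M'$, where $M'$ is an independent copy of $M_{\ell-h}$. By (3.5), $\mathbb E|M'-1|\to0$. Now use (3.2), and note that $M_m(\delta_0)$ has the law of $W_m$.

For (b), fix $j$. The expectation is at most $o(1)+2\mathbb E|W-W_j|+C_j|f|_2$, and $|f|_2^2\le2\theta$. ∎

### 4.1. The time scale

*Proof of Proposition 3.3(a).* Give the individuals of generation $0$ independent symmetric signs, and let each child inherit the sign of its parent. Denote the signs by $\xi_t(x)$ and put $X_t=\sum_xz_t(x)\xi_t(x)$. Then
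$$\pi_N=\mathbb E(X_\ell/M_\ell)^2.$$
Given the history up to time $t$, the terms of $X_{t+1}$ are independent. The term at $x$ has mean $P(z_t\xi_t)(x)$, and its variance lies between $\chi$ and $1+\chi$ times $(Pz_t(x))^2$. So $X$ is a martingale. Since $\mathbb EX_0^2=1/N\le\Theta$, we have $\mathbb EX_\sigma^2\asymp\Theta$. Together with (3.5), this gives $\pi_N\le C\Theta$.

The increments of $X$ and of $M$ have conditional fourth moments at most $C|z_t|_2^4$. If $M_\sigma>K\ge4$, the last increment of $M$ is at least $M_\sigma/2$. Hence $\mathbb E[M_\sigma^2;M_\sigma>K]\le CK^{-2}\Theta$. Since $x^2/y$ is convex and $|X_t|\le M_t$, a large fixed $K$ gives
$$\mathbb E[X_\ell^2/M_\ell]\ge\mathbb E[X_\sigma^2/M_\sigma]\ge K^{-1}\big(\mathbb EX_\sigma^2-CK^{-2}\Theta\big)\ge c\,\Theta.$$

Now let $K'\ge2$. Condition at time $\sigma$ and distinguish $M_\sigma\le K'$ from $M_\sigma>K'$. By convexity and (3.5),
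$$\mathbb E[M_\ell;M_\ell>2K'^{\,2}]\le2\mathbb E(M_\ell-K'^{\,2})_+\le C\Theta\big(\mathbb E(M_\ell(\delta_0)-K')_++1/K'\big).$$
By Lemma 4.1(a), this is at most $c\Theta/2$ for a large fixed $K'$. Thus $\pi_N\ge c\Theta/(4K'^{\,2})$. ∎

For $\delta\in(0,1)$, let $\tau=\tau(\delta)$ be the first time at which $|z_t|_\infty>\delta$.

**Lemma 4.2.** *If $p>1+2/d$, then $\Theta\asymp\ell N^{-1}\mathbb E[W^2\wedge N^2]$. If $p\ge2$, then $\mathbb P(\tau<\sigma)=o(\Theta)$ for every $\delta$.*

*Proof.* Put $w_N=\mathbb E[(W/N)^2\wedge1]$. By Theorem 2.1, $w_N$ is of order $N^{-2}$, $N^{-2}\log N$ or $N^{-p}$, according as $p>2$, $p=2$ or $p<2$. Choose $q<\alpha$ so close to $\alpha$ that
$$\gamma:=d(q-1)/2-1>0,\qquad N^{-q}m^{-\gamma}=o(N^{-\alpha}).$$

For $3L^2\le t<\ell$, put $s=t-2L^2$, $E_t=\{\sigma>s\}$ and $f=Nz_s$. Note that $\mathbb P(E_t)\to1$ uniformly in $t$. A telescoping sum gives
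$$Nz_t(x)=A_{t-m,t}P^{t-m-s}f(x)+\sum_{u=s+1}^{t-m}\sum_y(Y_u(y)-1)\,P^{u-s}f(y)\,A_{u,t}\delta_y(x).$$
Since $E_t\subset\{M_{s-L^2}\le2\}$, Lemma 3.1(a) gives $\mathbb E[f(y)^q;E_t]\le C$. Given $\mathcal F_s$, the double sum is a sum of martingale differences when ordered by decreasing $u$. Its $q$th moment on $E_t$ is therefore at most $C\sum_{j=m}^{2L^2}a_j\le Cm^{-\gamma}$.

By (2.1), on $E_t$ the first term lies between two constant multiples of $A_{t-m,t}1(x)$. This variable is independent of $E_t$ and has the law of $YW_{m-1}$. Letting $L\to\infty$ in Lemma 3.1(a) gives the same bound on $a_j$ in $\mathbb Z^d$, whence $\mathbb E|W-W_{m-1}|^q\le Cm^{-\gamma}$. We conclude that
$$\mathbb E[z_t(x)^2\wedge1;E_t]\asymp w_N,\qquad\mathbb P(z_t(x)>\delta,E_t)\le C_\delta N^{-p}+o(N^{-\alpha}).\tag{4.1}$$

By (3.3), the times $t<3L^2$ contribute $o(\Theta)$ to $\Theta$ and to $\mathbb P(\tau<\sigma)$. Summing (4.1) over $t$ and $x$ gives $\Theta\le C\ell Nw_N$. For the converse, separate the times before and after $\sigma$:
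$$c\,\ell Nw_N\le\Theta+\mathbb E\Big[\sum_{\sigma\le t<\sigma+2L^2}|z_t|_q^q;\ \sigma<\ell\Big]\le\Theta+\mathbb E[M_\sigma^q;\sigma<\ell]\sum_{j<2L^2}a_j\le C\Theta.$$
Finally, for $p\ge2$ the second bound in (4.1) is $o(w_N)$. Summing it proves the last assertion. ∎

When $p<2$, peaks of fitness tend to grow, in the following sense.

**Lemma 4.3.** *Let $p<r\le2$. On $\mathbb Z^d$, and on $\mathbb T$ for large $L$, every bounded stopping time $\rho$ satisfies*
$$\mathbb E\sum_{t<\rho}|f_t|_r^r\le C\,\mathbb E|f_\rho|_r^r .$$
*Moreover,*
$$\mathbb E\sum_{t<\sigma}|z_t|_r^r\le C\Theta.\tag{4.2}$$

*Proof.* The support of $A_{0,t}\delta_0$ has at most $(2t+1)^d$ points. By Theorem 2.1, there is therefore $t_1$ with $\mathbb E|A_{0,t_1}\delta_0|_r^r\ge2$. Since $y^r$ is superadditive, $\mathbb E|A_{0,t_1}f|_r^r\ge2|f|_r^r$ for all $f\ge0$.

Put $\Phi(f)=\sum_{t<t_1}\mathbb E|A_{0,t}f|_r^r$, so that $\Phi(f)\le C|f|_r^r$. Then
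$$\mathbb E[\Phi(f_{t+1})\mid\mathcal F_t]-\Phi(f_t)\ge|f_t|_r^r,$$
and optional stopping gives the first claim. For (4.2), use (3.5) when $M_\sigma\notin[1/2,2]$. Otherwise $|z_\sigma|_r^r\le2|z_\ell|_2^{r-1}$, whose mean is at most $2\varepsilon_N^{r-1}$. ∎

*Proof of Theorem 1.2.* We have $c_N\asymp\Theta/\ell$, so Lemma 4.2 settles the case $p>1+2/d$. Let $p=1+2/d$. We already know that $c_N\le1/\ell=o(L^{-2})$. For $t<\sigma$ we have $|z_t|_r^r\ge2^{-r}N^{1-r}$. So (4.2) gives $c_N\ge c(r)N^{1-r}$ for every $r\in(p,2]$. It remains to note that $N^{1-p}=L^{-2}$. ∎

### 4.2. Convergence to Kingman's coalescent when $p\ge2$

*Proof of Proposition 3.3(b),(c) for $p\ge2$.* Put $\rho=\sigma\wedge\tau$ and $u_t=|z_t|_2^2\mathbf 1\{t<\rho\}$. By the Burkholder–Rosenthal inequality,
$$\mathbb E(M_\rho-1)^4+\mathbb E(X_\rho-X_0)^4\le C\,\mathbb E\Big(\sum_tu_t\Big)^2\le C\,\mathbb E\sum_tu_t\,\mathbb E\Big[\sum_{s\ge t}u_s\,\Big|\,\mathcal F_t\Big].$$
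On $\{t<\rho\}$ we have $|z_t|_1\le2$ and $|z_t|_\infty\le\delta$. By Lemmas 2.2 and 4.1(b), the inner expectation tends to zero uniformly as $N\to\infty$ and then $\delta\to0$. So the right side, divided by $\Theta$, tends to zero in the same limit.

If $\tau\ge\sigma$ and $|M_\rho-1|<1/2$, then $\rho=\ell$. Using Lemma 4.2 and $\mathbb EX_0^4\le3/N^2$, we obtain (b) and
$$\mathbb E(X_\ell/M_\ell)^4=o(\Theta).$$

We finish as in Möhle's criterion [15]. Let $v_y$ be the fraction of $M_\ell$ carried by the descendants of $(0,y)$. The merged replicas choose their ancestors independently according to $(v_y)$. We have $\mathbb E\sum v_y^2=\pi_N$. Averaging over the signs, the last display gives $\mathbb E(\sum v_y^2)^2=o(\pi_N)$. By the Cauchy–Schwarz inequality,
$$\mathbb E\sum v_y^3\le\mathbb E\Big(\sum v_y^2\Big)^{3/2}=o(\pi_N).$$
So triple mergers and simultaneous mergers have probability $o(\pi_N)$, which proves (c). ∎

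### 4.3. Convergence to the Beta-coalescent when $p<2$

The two-sided bounds of Theorem 2.1 do not determine the merger rates. We need regular variation, uniformly over initial profiles. For summable $f\ge0$ on $\mathbb Z^d$, put
$$F(f)=\mathbb E(W(f)-1)_+.$$

**Proposition 4.4.** *Let $p<2$.*

*(a) $F(f)\le C|f|_1^p$. For $0<v\le1$,*
$$\mathbb E[W(f)(W(f)\wedge v)]\le C|f|_1^2+Cv^{2-p}F(f).$$

*(b) Let $\Psi\in C^2[0,\infty)$ satisfy $\Psi(0)=\Psi'(0)=0$, with $\Psi''$ bounded and integrable. For each $\eta>0$ there is $C_\eta$ such that, for all $f$,*
$$\Big|\mathbb E\Psi(W(f))-F(f)\int_0^\infty\Psi''(x)x^{1-p}\,dx\Big|\le\eta F(f)+C_\eta|f|_1^2.$$

*Proof.* See Appendix B. ∎

The strategy is to stop the population when a site first carries mass $\delta$. We split the profile at that time into small clumps and a diffuse background. The clumps then evolve independently, as on $\mathbb Z^d$. At most one of them becomes large, and the replicas that pass through it are the ones that merge. We never need to compute how often this happens, and for this reason the argument also covers the critical point.

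*Proof of Proposition 3.3(b),(c) for $p<2$.* Fix $r\in(p,2)$ and let $0<\theta<\delta$. Call a quantity *negligible* if its ratio to $\Theta$ tends to zero when $N\to\infty$, then $\theta\to0$, then $\delta\to0$, in the sense of upper limits.

*Step 1: before the first peak.* By (4.2),
$$\mathbb E\sum_{t<\sigma\wedge\tau}|z_t|_2^2\le C\delta^{2-r}\Theta,\tag{4.3}$$
which is negligible. Hence $\mathbb E(M_{\sigma\wedge\tau}-1)^2$ is negligible. By (2.2), so is the mean weight of the pairs whose last meeting occurs before $\sigma\wedge\tau$.

Let $G=\{\tau<\sigma,\ \tau\le\ell-m\}$. We have $\mathbb P(G)\le\delta^{-2}\Theta$, and (3.3) gives $\mathbb P(\ell-m<\tau<\sigma)\le C\delta^{-2}\varepsilon_N$. So outside $G$, up to a negligible probability, $\sigma=\ell\le\tau$ and $M_\ell\ge1/2$. A meeting at time $\ell$ then has conditional probability at most $2|z_\ell|_2$. Thus $G^c$ contributes negligibly to the probability of any meeting, and to $\mathbb P(M_\ell<1/2)$.

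From now on we work on $G$, and $\mathbb E_\tau$ denotes expectation given $\mathcal F_\tau$. Call a variable *small* if it tends to zero in conditional probability, uniformly on $G$, as $N\to\infty$ and then $\theta\to0$. Since $\mathbb P(G)\le\delta^{-2}\Theta$, a bounded small variable has negligible expectation on $G$.

*Step 2: the clumps.* At most $2/\theta$ sites satisfy $z_\tau(x)>\theta$. Join two of them when their distance is at most $2m$. Let $g_1,g_2,\dots$ be the restrictions of $z_\tau$ to the connected components, and let $g_0$ be the remainder. Sums over $i$ will exclude $i=0$. Each component has diameter at most $4m/\theta$, so it can be viewed in $\mathbb Z^d$. Put
$$\mathsf S=\sum_i|g_i|_1^2,\qquad\mathsf F=\sum_iF(g_i).$$

Let $B$ be a cube of side $m^2$, and put $D(f)=|B|^{-1}|\mathbf 1_B*f|_2^2$. Then
$$\mathbb E[D(z_{t+1})\mid\mathcal F_t]=D(Pz_t)+\chi|Pz_t|_2^2\le D(z_t)+\chi|z_t|_2^2,$$
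and $D(z_0)=|B|/N\le\varepsilon_N$. The clumps are much smaller than $B$, so $\mathsf S\le2D(z_\tau)$ for large $N$. By (4.3),
$$\mathbb E[\mathsf S;G]\ \text{ is negligible}.\tag{4.4}$$

During $m$ steps the clumps use disjoint sets of weights and evolve as on $\mathbb Z^d$. By Lemma 4.1, we can therefore construct conditionally independent variables $W^{(i)}$, with the laws of $W(g_i)$, such that
$$\sum_i\mathbb E_\tau\big||A_{\tau,\ell}g_i|_1-W^{(i)}\big|+\mathbb E_\tau\big||A_{\tau,\ell}g_0|_1-|g_0|_1\big|\quad\text{is small}.\tag{4.5}$$

Choose a non-zero convex $\Psi$ as in Proposition 4.4(b), with $\Psi(x)\le(x-2)_+$. That proposition gives
$$c\,\mathsf F-C\mathsf S\le\sum_i\mathbb E_\tau(W^{(i)}-2)_+\le\mathbb E_\tau\Big(\sum_iW^{(i)}-2\Big)_+.$$
By (3.5), $\mathbb E(M_\ell-2)_+\le C\Theta$. Using (4.4) and (4.5), we get
$$\mathbb E[\mathsf F;G]\le C\Theta+\text{a negligible term},\tag{4.6}$$
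where $C$ does not depend on $\delta$ or $\theta$.

*Step 3: which replicas meet.* Say that a path has type $i\ge0$ if $S_\tau$ lies in the support of $g_i$. By (2.3), the pairs of the same non-zero type that do not meet have conditional mean weight at most $\mathsf S$.

Two paths of different non-zero types cannot meet during $[\tau,\tau+m]$. The sum $\sum_{\tau+m\le t\le\ell}|z_t|_2^2$ is small, by Lemmas 2.2 and 4.1(a) and Doob's inequality. For pairs containing a path of type $0$, we use
$$\sum_{t=\tau}^\ell\langle A_{\tau,t}g_0,z_t\rangle\le\Big(\sum_{t=\tau}^\ell|A_{\tau,t}g_0|_2^2\Big)^{1/2}\Big(\sum_{t=\tau}^\ell|z_t|_2^2\Big)^{1/2}.$$
The first factor is small by Lemmas 2.2 and 4.1(b). The second is conditionally tight by Lemma 2.2. By (2.2), in both cases the pairs that meet during $[\tau,\ell]$ have small weight.

Together with Step 1, this proves the following. On $G\cap\{M_\ell\ge1/2\}$, up to a negligible probability, *two replicas meet if and only if they have the same non-zero type.*

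*Step 4: at most one clump grows.* Fix $\eta\in(0,1/10)$, and then $v\in(0,\eta)$ with $v^{2-p}\le\eta^3$. Put $u=\mathsf S+\eta^3\mathsf F$. By Proposition 4.4(a),
$$\sum_i\mathbb E_\tau[W^{(i)}(W^{(i)}\wedge v)]\le Cu,\qquad\mathsf F\le C\mathsf S^{(p-1)/2}\le C.\tag{4.7}$$
For any fixed $s>0$, the part of $G$ where $\mathsf S>s$ or $|M_\tau-1|>\eta$ has negligible probability. We discard it.

Let $\mathsf N$ be the number of indices with $W^{(i)}>v$. If $s$ is small enough in terms of $\eta$ and $v$, then (4.7) and independence give
$$\sum_i\mathbb E_\tau(W^{(i)}-v)_+\le Cu/v\le\eta,\qquad\mathbb E_\tau[\mathsf N(\mathsf N-1)]\le(Cu/v^2)^2\le u.\tag{4.8}$$
The conditional variance of $\sum_i(W^{(i)}\wedge v)$ is at most $Cu$. Let $W^*=\max_iW^{(i)}$, attained at $i^*$. By Chebyshev's inequality, (4.5) and (4.8),
$$\mathsf N\le1\quad\text{and}\quad|M_\ell-1-W^*|\le5\eta,\tag{4.9}$$
except with conditional probability $C\eta^{-2}u$ plus a small term.

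Write $\approx$ for equality up to $O(\eta\Theta)$ plus a negligible term. By (4.4) and (4.6), $\mathbb E[\eta^{-2}u;G]\approx0$. Since (4.9) implies $M_\ell\ge1/2$, and $\eta$ is arbitrary, part (b) follows.

*Step 5: the rates.* Given the weights, the types of the replicas are independent. Type $i$ has probability $x_i=|A_{\tau,\ell}g_i|_1/M_\ell$. On (4.9), up to small terms,
$$\sum_{i\ne i^*}x_i^2\le C\sum_i(W^{(i)}\wedge v)^2,\qquad x_{i^*}=\frac{W^*}{1+W^*}(1+O(\eta)).$$
By (4.7), the probability that two replicas share a non-zero type other than $i^*$ is $\approx0$. By Step 3, up to such an error, the replicas of type $i^*$ merge and nothing else happens. This proves the last assertion of (c).

Let $\pi_{b,k}$ be the probability in the first assertion of (c), and put $\Psi(x)=x^k(1+x)^{-b}$. On (4.9), up to a small term,
$$x_{i^*}^k(1-x_{i^*})^{b-k}=\Psi(W^*)+O\big(\eta\,(W^*\wedge1)^2\big).$$
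By Proposition 4.4(a), $\mathbb E_\tau(W^*\wedge1)^2\le C(\mathsf S+\mathsf F)$. Moreover, we always have
$$0\le\sum_i\Psi(W^{(i)})-\Psi(W^*)\le\sum_i(W^{(i)}\wedge v)^2+\mathsf N(\mathsf N-1).$$
Combining these bounds with (4.4), (4.6)–(4.8) and Proposition 4.4(b), we find
$$\pi_{b,k}\approx\mathbb E[\mathsf F;G]\int_0^\infty\Psi''(x)x^{1-p}\,dx=p(p-1)\,B(k-p,b-k+p)\,\mathbb E[\mathsf F;G].$$
The equality comes from two integrations by parts. Since $\pi_{2,2}=\pi_N$, we get $\pi_{b,k}-\lambda_{b,k}\pi_N\approx0$. The left side does not depend on $\theta$, $\delta$ or $\eta$. It is therefore $o(\Theta)$, which is $o(\pi_N)$ by part (a). ∎

## Appendix A: Proof of Lemma 3.1

On $\mathbb Z^d$, local limit theorems beyond the $L^2$ phase are due to Junk [10] and, in the whole weak disorder phase, to Junk and Lacoin [13]. The latter also bound point-to-point moments by a recursion. We need the estimates on the torus, so we give a proof.

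Fix $1<q<q'<\alpha$. "Interpolation" means Hölder's inequality between $L^1$ and $L^{q'}$. Unless stated otherwise, the initial profile is $\delta_0$.

*Step 1: the total mass.* By Minkowski's inequality, $\|M_t(\delta_0)\|_q$ is submultiplicative in $t$, and it is non-decreasing. So it suffices to bound it at $t=\lfloor\eta L^2\rfloor$, for some small $\eta$.

Cut $[0,t]$ into $2^k$ intervals of nearly equal length. Let $E_k$ be the set of paths which, during each interval, stay within distance $L/3$ of their position at its start. The weight of such confined paths from a given point has the same law as on $\mathbb Z^d$. Hence $\|\nu(E_k)\|_{q'}\le C^{2^k}$. On the other hand,
$$\mathbb E\nu(E_{k-1}^c)\le C2^ke^{-c2^k/\eta}.$$
By interpolation, $\sum_{k\ge1}\|\nu(E_k\setminus E_{k-1})\|_q$ is bounded if $\eta$ is small. Every path belongs to some $E_k$, so the first bound in (a) follows.

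*Step 2: the mass settles.* On $\mathbb Z^d$, Lemma 2.2 shows that $\sum_t|A_{0,t}\delta_0|_2^2<\infty$ a.s. By uniform integrability, $e_j:=\mathbb E|A_{0,j}\delta_0|_2\to0$. On the torus, conditioning at time $t-j$ gives, for any $f\ge0$,
$$\mathbb E|f_t|_2\le e_j|f|_1\qquad(j\le t,\ j\le L/3).\tag{A.1}$$

Let $t=\lfloor\eta L^2\rfloor$ and let $j$ be fixed. Comparing confined paths with $\mathbb Z^d$, we obtain
$$\mathbb E|M_t(f)-M_j(f)|\le(Ce^{-c/\eta}+\mathbb E|W-W_j|)\,|f|_1.$$
We also have $\mathbb E|M_j(f)-|f|_1|\le C_j|f|_2$. Apply these bounds to $O(K/\eta)$ consecutive intervals of length $t$. By (A.1), the terms $C_j|f|_2$ tend to zero in mean for every interval but the first. Letting $L\to\infty$, then $j\to\infty$, then $\eta\to0$, we get
$$\lim_{j\to\infty}\limsup_{L\to\infty}\mathbb E|M_{KL^2}(\delta_0)-M_j(\delta_0)|=0.\tag{A.2}$$

*Step 3: test functions.* Let $f=\delta_0$, $0\le\varphi\le1$ and $j\le t\le KL^2$. The martingale $\langle f_s,P^{t-s}\varphi\rangle$, $j\le s\le t$, has bracket at most $\chi\sum_{j\le s<t}|f_s|_2^2$. This is small in probability by Lemma 2.2 and (A.2). Step 1, with exponent $q'$, upgrades the conclusion to
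$$\lim_{j\to\infty}\limsup_{L\to\infty}\ \sup_{t,\varphi}\big\|\langle f_t,\varphi\rangle-\langle f_j,P^{t-j}\varphi\rangle\big\|_q=0.\tag{A.3}$$
This holds for every exponent below $\alpha$, in particular for $q'$.

*Step 4: the pointwise bound.* Put $\kappa_t=\max_x\|A_{0,t}\delta_0(x)\|_q$. By Step 1 and Minkowski's inequality, it suffices to treat $t\le L^2$. Let $\eta=1-1/q$ and let $\rho>0$ be small. Put $R=\rho\sqrt t$ and $u=\lceil\rho^{2+\eta}t\rceil$. For large $t$, write $t=t_1+2u+t_2$ with $t_1,t_2\ge t/3$. Then
$$A_{0,t}\delta_0(x)=\langle g,A'f\rangle,$$
where $f=A_{0,t_1}\delta_0$, $A'=A_{t_1,t_1+2u}$ and $g=A^*_{t-t_2,t}\delta_x$ are independent. Split $A'=A^{\rm in}+A^{\rm out}$, according as the path stays within distance $R$ of its starting point or not.

A path counted in $A^{\rm out}$ has diameter at least $R/2$ during one of the two halves of the time interval. Bound the total weight of that half by interpolation, after time reversal if it is the second half. Bound the other half by $\kappa_u$. This gives
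$$\|\langle g,A^{\rm out}f\rangle\|_q\le C\kappa_u\exp(-c\rho^{-\eta}).$$

Given $f$ and $g$, the mean of $\langle g,A^{\rm in}f\rangle$ is at most $Cu^{-d/2}|f|_1|g|_1$. To bound its fluctuation, partition $\mathbb T$ into boxes $B$ with sides between $R$ and $3R$. Let $B^*$ be the $R$-neighbourhood of $B$, and write $f(B)=\sum_{y\in B}f(y)$. The terms $\langle g,A^{\rm in}(f\mathbf 1_B)\rangle$ split into a bounded number of conditionally independent families. Each term has conditional $L^q$ norm at most $\kappa_{2u}f(B)g(B^*)$. By the von Bahr–Esseen inequality, the $q$th moment of the centred sum is at most
$$C\kappa_{2u}^q\sum_B\mathbb Ef(B)^q\ \mathbb Eg(B^*)^q.$$

By (A.3) and time reversal, there is $t_0(\rho)$ such that, for $t_0(\rho)\le t\le L^2$,
$$\|f(B)\|_{q'}+\|g(B^*)\|_{q'}\le C\rho^d,$$
with $C$ independent of $\rho$. Interpolating with the Gaussian bound on $\mathbb Ef(B)$ gives $\sum_B\mathbb Ef(B)^q\le C\rho^{d(q-1)}$. So the centred sum has $L^q$ norm at most $C\rho^{d+d\eta}\kappa_{2u}$. Altogether,
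$$t^{d/2}\kappa_t\le C_\rho+C\big(\rho^{d\eta/2}+\rho^{-2d}e^{-c\rho^{-\eta}}\big)\max_{s<t}s^{d/2}\kappa_s.$$
Choose $\rho$ so that the coefficient of the maximum is at most $1/2$. Induction then gives $\kappa_t\le Ct^{-d/2}$.

The bound on $a_t$ follows by interpolating this estimate, for the exponent $q'$, with the Gaussian bound on $P^t(0,x)$. This proves (a).

*Step 5: loss of memory.* Take first $h=KL^2$, with $K$ fixed. Let $f=A_{0,h}\delta_0$ and $g=A^*_{h,2h}\delta_x$. The left side of (3.1) is the average over $x$ of
$$\mathbb E\big|\langle f,Ng\rangle-\langle Uf,Ng\rangle\big|.$$
By (a), replacing $Ng$ by $Ng\wedge a$ costs at most $C_Ka^{1-q}$. By (A.3), applied given $g$, we may then replace $f$ by $P^{h-j}A_{0,j}\delta_0$. The cost of this vanishes as $L\to\infty$ and then $j\to\infty$. By (2.1), what remains is at most $Ce^{-cK}$. So the upper limit in $L$ of the left side of (3.1) is at most $Ce^{-cK}$.

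For fixed $K$, the left side of (3.2) tends to zero uniformly in $f$ and $t\ge m$. To see this, condition at time $t-m$ and use (A.1) and (A.2). For constant $f$ and $t<m$, use in addition that $|f|_2=N^{-1/2}$, so that the first $j$ steps contribute at most $C_jN^{-1/2}$. Letting $K=K_N\to\infty$ slowly enough proves (b). ∎

## Appendix B: Proof of Proposition 4.4

We work on $\mathbb Z^d$, with $p<2$. The function $F$ is convex, increasing and translation invariant, and $F(f_t)$ is a martingale. By convexity and Theorem 2.1,
$$c(|f|_\infty\wedge1)^p\le F(f)\le C|f|_1^p.\tag{B.1}$$
For $e\ge0$ and $a\ge1$, convexity gives $F(f+e)-F(f)\le a^{-1}F(f+ae)$. Take $e=|f-g|$ pointwise and $a=(|f|_1+|g|_1)/|e|_1$. We get
$$|F(f)-F(g)|\le C|f-g|_1(|f|_1+|g|_1)^{p-1}.\tag{B.2}$$

Let $\tau_v=\inf\{t:|f_t|_\infty>v\}$, and set $M_\infty(f)=W(f)$. The next lemma says that a large mass must be localized. Estimates of this kind appear in [5, 11].

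**Lemma B.1.** *For $0<v\le1$, we have $\mathbb EM_{\tau_v}(f)^2\le C|f|_1^2+Cv^{2-p}F(f)$.*

*Proof.* Let $\rho=\tau_v\wedge t$ and $\Sigma=\mathbb E\sum_{s<\rho}|f_s|_2^2$, so that $\mathbb EM_\rho(f)^2\le|f|_1^2+\chi\Sigma$. Lemma 4.3 with $r=2$ gives $\Sigma\le C\mathbb E[|f_\rho|_\infty M_\rho(f)]$. By Young's inequality,
$$\Sigma\le C|f|_1^2+C\,\mathbb E|f_\rho|_\infty^2.$$
If $\rho\ge1$ and $|f_\rho|_\infty>Kv$, the weight at a maximizing site exceeds $K$. Hence
$$\mathbb E[|f_\rho|_\infty^2;|f_\rho|_\infty>Kv]\le|f|_1^2+\mathbb E[Y^2;Y>K]\,\Sigma.$$
For a large fixed $K$, the last term can be absorbed into the left side of the previous display. By (B.1) and optional stopping, $\mathbb P(|f_\rho|_\infty>s)\le CF(f)s^{-p}$ for $s\le K$. Integrating against $2s\,ds$ over $[0,Kv]$ gives $Cv^{2-p}F(f)$. Let $t\to\infty$ and apply Fatou's lemma. ∎

Conditioning at time $\tau_v$ gives $\mathbb E[W(f)(W(f)\wedge v)]\le\mathbb EM_{\tau_v}(f)^2$. This proves Proposition 4.4(a).

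The following lemma plays the role of the non-arithmetic condition in Kesten's theorem on products of random matrices [14]. It shows that a localized profile can be driven to a fixed shape, with a freely chosen amplitude.

**Lemma B.2.** *There is $\psi\ge0$ with $|\psi|_1=1$ and the following property. For all $a,a'\ge1$ and $\eta\in(0,1/2)$, there are $t\in\mathbb N$, $D>1$ and $c>0$ such that each $f$ with $1\le f(0)\le|f|_1\le a$ admits $s\ge1$ for which*
$$\mathbb P\Big(|f_t-us\psi|_1\le\eta us,\ \max_{i\le t}|f_i|_1\le D\Big)\ge c\qquad\text{for all }u\in[1,a'].$$

*Proof.* Choose $0<y_-<1<y_+$ in the support of $Y$. Let $V=y_+$ on a large cube $B\ni0$, and $V=y_-$ elsewhere. Consider $\mathsf K=(VP)^2$, acting on functions on the even sublattice.

On $l^2$, the operator $\mathsf K$ is conjugate to the non-negative self-adjoint operator $(V^{1/2}PV^{1/2})^2$. Its spectral radius $\lambda$ exceeds $1$ if $B$ is large. Also, $\mathsf K$ is a finite rank perturbation of $y_-^2P^2$. So, outside the disc of radius $y_-^2$, its spectrum consists of isolated eigenvalues, with the same generalized eigenspaces on $l^1$ and on $l^2$. By irreducibility and the Perron–Frobenius theorem, $\lambda$ is simple. Hence, in operator norm on $l^1$,
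$$\lambda^{-j}\mathsf K^j\to\psi\,\langle\psi^*,\cdot\rangle.$$
Here $\psi$ and $\psi^*$ are positive on the even sublattice, $|\psi|_1=1$, $\psi^*$ is bounded and $\langle\psi^*,\psi\rangle=1$.

Let $V'$ be obtained from $V$ by putting $y_+$ at one even site $x_0\notin B$, and let $\mathsf K'=V'PVP$. Then $\langle\psi^*,\mathsf K'\psi\rangle=\lambda(1+\zeta)$, where
$$\zeta=(y_+/y_--1)\,\psi^*(x_0)\psi(x_0)>0.$$
Choose $x_0$ so far away that $\zeta<\eta/4$, and then $k$ with $(1+\zeta)^k\ge a'$. For $0\le i\le k$, the product
$$\mathsf T_i=\mathsf K^j(\mathsf K'\mathsf K^j)^i(\mathsf K^{j+1})^{k-i}$$
represents $t=2j+2k(j+1)$ steps of the dynamics with prescribed weights. As $j\to\infty$,
$$\lambda^{-t/2}\mathsf T_i\to(1+\zeta)^i\,\psi\,\langle\psi^*,\cdot\rangle.$$

Let $f'$ be the restriction of $f$ to the even sites within distance $t$ of $B\cup\{x_0\}$. Put $s=\lambda^{t/2}\langle\psi^*,f'\rangle$, so that $s\ge\lambda^{t/2}\psi^*(0)$. Given $u$, choose $i$ with $(1+\zeta)^i\le u<(1+\zeta)^{i+1}$. Require the finitely many weights reachable from those even sites in $t$ steps to be very close to the values defining $\mathsf T_i$. This event has positive probability, bounded below independently of $f$ and $u$.

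The paths issued from $f-f'$ meet only unconstrained weights and weights below $1$. Given the event, their mass is a supermartingale, so it stays below $2a$ with probability at least $1/2$. For large $j$, the number $2a$ is an arbitrarily small fraction of $s$. All the masses up to time $t$ are then bounded by a constant $D$, and the lemma follows. ∎

*Proof of Proposition 4.4(b).* Fix $\varrho>1$. Put
$$\tilde F(f)=\varrho^{-p}F(\varrho f),\qquad H=F+\tilde F,\qquad R=\tilde F/H.$$
We claim that
$$R(f)\to\tfrac12\quad\text{uniformly as }|f|_1^2/H(f)\to0.\tag{B.3}$$

Let $\mathbb Q$ be the probability measure with density
$$\frac{(W(f)-1)_++\varrho^{-p}(\varrho W(f)-1)_+}{H(f)}.$$
Its density on $\mathcal F_t$ is $H(f_t)/H(f)$. So $R_t=R(f_t)$ is a $\mathbb Q$-martingale with values in $[0,1]$.

Let $G_v=\{\tau_v<\infty,\ |f_{\tau_v}|_1\le av\}$. The density of $\mathbb Q$ is at most $CW(f)^2/H(f)$. Using (B.1) and Lemma B.1, we get, for $v\le1\le a$,
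$$\mathbb Q(G_v^c)\le C\big(1+(av)^{p-2}\big)\frac{\mathbb EM_{\tau_v}(f)^2}{H(f)}\le C(v^{2-p}+a^{p-2})+C_v\frac{|f|_1^2}{H(f)}.\tag{B.4}$$
Fix a small $\eta>0$, and then $a$ with $Ca^{p-2}\le\eta$.

If $0<\varrho^kw\le1$, then (B.1) shows that
$$\prod_{i<k}\frac{\tilde F(\varrho^iw\psi)}{F(\varrho^iw\psi)}=\varrho^{-kp}\,\frac{F(\varrho^kw\psi)}{F(w\psi)}$$
lies between two positive constants that do not depend on $k$. Hence, for a large $k=k(\eta)$, the numbers $R(\varrho^iw\psi)$, $i<k$, are neither all above $\frac12+\eta$ nor all below $\frac12-\eta$.

Suppose that $G_v$ holds and $|R_{\tau_v}-\frac12|\ge3\eta$. Apply Lemma B.2, with $a'=\varrho^k$, to a translate of $f_{\tau_v}/v$. Provided $v\le1/(2D)$, we have $\varrho^ksv\le1$. So one of the targets $\varrho^isv\psi$ has a value of $R$ at distance at least $2\eta$ from $R_{\tau_v}$.

By (B.1) and (B.2), the accuracy in Lemma B.2 can be chosen, independently of $v$, so that on the event of that lemma
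$$|R_{\tau_v+t}-R_{\tau_v}|\ge\eta,\qquad H(f_{\tau_v+t})\ge cH(f_{\tau_v}),\qquad\tau_v+t<\tau_{Dv}.$$
By the second inequality, this event has conditional $\mathbb Q$-probability at least some $c'>0$, independent of $v$ and $f$. Therefore
$$\mathbb E_{\mathbb Q}(R_{\tau_{Dv}}-R_{\tau_v})^2\ge c'\eta^2\,\mathbb Q\big(G_v,\ |R_{\tau_v}-\tfrac12|\ge3\eta\big).$$

Apply this to $J=\lceil1/(c'\eta^3)\rceil$ levels $v_0,Dv_0,\dots,D^{J-1}v_0$. Choose $v_0$ so small that all these levels satisfy $v\le1/(2D)$ and $Cv^{2-p}\le\eta$. By orthogonality of martingale increments, the left sides add up to at most $1$. So at one of the levels the last probability is at most $\eta$. At that level, (B.4) gives
$$|R(f)-\tfrac12|=|\mathbb E_{\mathbb Q}R_{\tau_v}-\tfrac12|\le7\eta$$
as soon as $|f|_1^2/H(f)$ is small enough. This proves (B.3).

By (B.3), for every $\eta>0$ we have $|\tilde F(f)-F(f)|\le\eta H(f)+C_\eta|f|_1^2$ for all $f$. Now $\mathbb E(W(f)-x)_+=xF(f/x)$. Apply the bound with $\varrho=1/x$ if $x<1$, and to $f/x$ with $\varrho=x$ if $x>1$. For all $x,\eta>0$, we obtain
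$$\big|\mathbb E(W(f)-x)_+-x^{1-p}F(f)\big|\le\eta F(f)+C_{x,\eta}|f|_1^2.\tag{B.5}$$
By monotonicity in $x$, the constant can be taken uniform on compact subsets of $(0,\infty)$.

Finally,
$$\mathbb E\Psi(W(f))=\int_0^\infty\Psi''(x)\,\mathbb E(W(f)-x)_+\,dx.$$
By part (a), the interval $[0,v]$ contributes at most $C|f|_1^2+Cv^{2-p}F(f)$ in absolute value. The interval $[1/v,\infty)$ contributes at most $F(f)\int_{1/v}^\infty|\Psi''|$. Choose $v$ small and use (B.5) on $[v,1/v]$. ∎
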